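\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\bS}{\mathbf S}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfd}{\mathsf d}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\row}[1]{|#1|_{\mathrm r}}
\newcommand{\dia}[1]{|#1|_{\mathrm d}}

\begin{document}

\title[Norm Approximation without Condensation]{Norm Approximation of Interacting Bosons without Condensation}
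\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Bosons in $\rr^3$ with a repulsive pair potential $N^{3\beta-1}v(N^\beta x)$, where $0<\beta\le1$, so that the Gross--Pitaevskii regime is included. The known norm approximations of this dynamics assume that almost all particles initially occupy one orbital. We remove that assumption. We show that the many-body propagator is approximated, in operator norm on smooth states and uniformly for all times, by an explicit superposition of squeezed states transported by the nonlinear Schr\"odinger flow. The result applies to every $N$-body wave function whose one-particle density matrix is sufficiently smooth and localized, whatever its correlations. In particular, it applies to fragmented condensates. For $\beta=1$ the approximation can be chosen to depend on $v$ only through its scattering length. The main ingredients are an almost orthogonality theorem for squeezed states, with constants polynomial in the number of modes, and an approximate solution whose defect lies in finitely many sectors of Fock space.
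\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the Schr\"odinger equation for $N$ Bosons in $\rr^3$,
\begin{equation}\label{schr}
i\partial_t\Psi_N=\Big(\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}V(x_i-x_j)\Big)\Psi_N,\qquad V(x)=N^{3\beta-1}v(N^\beta x).
\end{equation}
Throughout, $0<\beta\le1$, and $v$ is an even measurable function with $0\le v(x)\le C\langle x\rangle^{-8}$. As $\beta$ grows, collisions become rarer and stronger. At the Gross--Pitaevskii endpoint $\beta=1$ the range of $V$ is comparable to its scattering length, and two-body scattering is no longer perturbative.

Our aim is to describe $\Psi_N(t)$ in $L^2(\rr^{3N})$, for all times and for general initial data, using only equations in a fixed number of variables. Chong and Zhao \cite{CZ} single out the case of arbitrary data as being beyond the available methods, and therefore work with squeezed states. We solve the problem for all data that are smooth and localized.

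Norm approximations near a condensate have a long history. For $\beta=0$ they go back to Hepp \cite{Hepp} and Ginibre and Velo \cite{GV}; see also \cite{GMM,LNS}. Singular interactions with $\beta<1$ were treated in, among others, \cite{NN,GM,BCS,BNNS,CZ}, and Caraci, Oldenburg and Schlein \cite{COS} reached $\beta=1$. For $\beta=0$ the dependence on time was recently improved in \cite{NRS,BBM}. To our knowledge, all these results assume complete Bose--Einstein condensation. This excludes, for example, two independently prepared clouds of $N/2$ atoms each.

Without condensation, the available results concern marginal densities. Their limits are mixtures of pure condensates, and the mixing measure is transported by the nonlinear flow. See Ammari and Nier \cite{AN} for general states and \cite{DFO,LM} for fragmented condensates. Such a measure does not determine the wave function, because it carries no information on the relative phases of the condensates in the mixture.

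To keep these phases we expand the initial state in coherent states, replace the evolution of each one by a squeezed state, and add the results. In finite dimensional semiclassical analysis this is the superposition of thawed Gaussians, a relative of the Herman--Kluk propagator; see \cite{Hel,CF,SR,LL}. Formulas of this kind are used in physics for Bosons on a few lattice sites \cite{Ray}. The difficulty in justifying one for \eqref{schr} is the addition of the errors. For a state with $D$ macroscopically occupied orbitals and fixed occupation numbers, the triangle inequality loses a factor of order $N^{D/4}$. This cancels even a rate $N^{-1/2}$ as soon as $D=2$, while general smooth data require $D$ to be a power of $N$. We prove that the errors are almost orthogonal, with a loss that is only polynomial in $D$.

\section{Background and Main Results}
\subsection{Notations and Earlier Results}
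Let $\mathfrak h=L^2(\rr^3)$, with inner product conjugate linear in the first variable. Let $\F=\F(\mathfrak h)$ be the Bosonic Fock space, $\Omega$ the vacuum, $\cN$ the number operator, and $\F_{\le n}$ the range of $1(\cN\le n)$. We write $a^*(f)=\int f(x)a_x^*\,dx$ and $a(f)=a^*(f)^*$. The second quantization of an operator $T$ is $d\Gamma(T)$. The Hamiltonian
\[
\cH=\cK+\frac12\int V(x-y)a_x^*a_y^*a_xa_y\,dxdy,\qquad \cK=d\Gamma(-\Delta),
\]
generates \eqref{schr} on the $N$-particle sector. The Weyl operators $W(z)=e^{a^*(z)-a(z)}$ satisfy
\[
a_xW(z)=W(z)(a_x+z(x)),\qquad W(z)W(z')=e^{-i\operatorname{Im}\ip z{z'}}W(z+z').
\]
A real-linear map is called symplectic if it preserves $\operatorname{Im}\ip\cdot\cdot$. On a complex subspace $E\subset\mathfrak h$ of dimension $D$, we let $dz$ be Lebesgue measure divided by $\pi^D$. Then
\begin{equation}\label{resolution}
\int_E|W(z)\Omega\rangle\langle W(z)\Omega|\,dz\quad\text{is the orthogonal projection onto }\F(E).
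\end{equation}

Kernels $q(x,y)$ are identified with operators, and juxtaposition of kernels means composition. Thus $\|q\|_2$ is the Hilbert--Schmidt norm. We also use the row and diagonal norms
\[
\row q=\sup_x\|q(x,\cdot)\|_2,\qquad \dia q=\sup_r\|q(\cdot+r,\cdot)\|_2 .
\]
By Sobolev's inequality in three of the six variables, both are at most $C\|q\|_{H^2}$. On kernels, $\Delta$ means $\Delta_x+\Delta_y$, and $\bS=-i\partial_t-\Delta$. For a symmetric kernel $g\in L^2$, put
\[
B(g)=\frac12\int g(x,y)a^*_xa^*_y\,dxdy .
\]
If $\|g\|_\op<1$, then $\|e^{B(g)}\Omega\|=\det(1-g\bar g)^{-1/4}$, and $e^{B(g)}\Omega$ is a multiple of the image of $\Omega$ under a unitary Bogoliubov transformation. The normalized multiples of $W(z)e^{B(g)}\Omega$ are the squeezed states.

We recall the two closest results; neither is used in the proofs. For $\beta<1$, the theorem of \cite{CZ} approximates the evolution of one regular squeezed state by a solution of the Hartree--Fock--Bogoliubov system, with error $Ce^{Ct}N^{-(1-\beta)/2}$. For $\beta=1$, the theorem of \cite{COS} treats an $H^6$ condensate with $O(1)$ excitations and a prescribed correlation structure, with error $C\exp(Ce^{C|t|})N^{-1/8}$.

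\subsection{The Effective System}
We include two-body scattering at momenta above $\mu=N^{1/4}$ in an effective potential $u$. Let $Y=\frac12\int_0^{\mu^{-2}}e^{s\Delta}ds$, a positive convolution operator on $\mathfrak h$, and define the functions
\begin{equation}\label{u}
u=NV^{1/2}\big[(1+V^{1/2}YV^{1/2})^{-1}V^{1/2}\big],\qquad \eta=Yu,\qquad \omega=e^{\Delta/\mu^2}u .
\end{equation}
Here the inverse is applied to the function $V^{1/2}\in\mathfrak h$. With $f=1-\eta/N$, these definitions give
\begin{equation}\label{scat}
u=NVf,\qquad -2\Delta\eta=u-\omega .
\end{equation}
Given $\phi$, put $J[w]=\iint w(x-y)|\phi(x)|^2|\phi(y)|^2dxdy$ and
\begin{align*}
\alpha(x,y)&=(u*|\phi|^2)(x)\delta(x-y)+u(x-y)\phi(x)\bar\phi(y),\\
m(x,y)&=\omega(x-y)\phi(x)\phi(y),\qquad m^\sharp(x,y)=u(x-y)\phi(x)\phi(y).
\end{align*}
The condensate $\phi$, the pair excitation function $\gamma$ and the scalar $\chi$ solve
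\begin{subequations}\label{system}
\begin{align}
i\partial_t\phi&=-\Delta\phi+F(\phi),\qquad F(\phi)=(u*|\phi|^2)\phi,&\phi_0&=z/\sqrt N,\label{phi-eq}\\
i\partial_t\gamma&=-\Delta\gamma+m+\alpha\gamma+\gamma\alpha^T+\gamma\bar m\gamma,&\gamma_0&=0,\label{gamma-eq}\\
i\partial_t\chi&=\tfrac12\ip m\gamma-\tfrac12J[Nu+\eta\omega],&\chi_0&=0.\label{chi-eq}
\end{align}
\end{subequations}
Equation \eqref{gamma-eq} is the Bogoliubov equation in the Riccati form introduced by Wu \cite{Wu}. Unlike the Hartree--Fock--Bogoliubov system, \eqref{system} is triangular. It defines the squeezed states
\begin{equation}\label{psi}
\psi_t(z)=e^{\chi_t}W(\sqrt N\phi_t)e^{B(\gamma_t)}\Omega,\qquad \psi_0(z)=W(z)\Omega .
\end{equation}

\subsection{Main Results}
Let $h=-\Delta+|x|^2$, and let $\Sigma$ be the space with norm $\|z\|_\Sigma=\|h^{5/2}z\|_2$, which is equivalent to $\|z\|_{H^5}+\||x|^5z\|_2$. For a finite dimensional subspace $E\subset\Sigma$ and $R>0$, define
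\begin{equation}\label{U}
\cU_t\Psi=\int_{E_R}\ip{\psi_0(z)}{\Psi}\,\psi_t(z)\,dz,\qquad E_R=\{z\in E:\|z\|_\Sigma\le R\sqrt N\}.
\end{equation}
Since $\psi_t(e^{i\theta}z)=e^{i\theta\cN}\psi_t(z)$, the operator $\cU_t$ commutes with $\cN$. Our results therefore apply directly to \eqref{schr}. Let $T_E$ be the operator on $E$ with $\ip z{T_Ez}=\|z\|_\Sigma^2$. Let $\F_{E,R}\subset\F(E)$ be the spectral subspace on which $d\Gamma(T_E)\le R^2N/4$.

\begin{theorem}\label{main1}
Let $0<\beta\le1$ and $R>0$. There are $C$ and $N_0$, depending only on $v,\beta,R$, with the following property. Let $N\ge N_0$, and let $E\subset\Sigma$ be a nonzero subspace such that
\begin{equation}\label{E}
D=\dim E\le N^{1/20},\qquad \|z\|_\Sigma\le N^{1/8}\|z\|_2\quad(z\in E).
\end{equation}
Then \eqref{system} has a global solution for each $z\in E_R$, and for every $\Psi\in\F$,
\begin{equation}\label{main-est}
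\sup_{t\in\rr}\|e^{-it\cH}\Psi-\cU_t\Psi\|\le CD^{5/2}N^{-1/8}\|\Psi\|+\operatorname{dist}(\Psi,\F_{E,R}).
\end{equation}
\end{theorem}

Because $D$ may be a power of $N$, a single operator $\cU_t$ serves for all smooth data.

\begin{theorem}\label{main2}
Let $0<\beta\le1$, $s>60$ and $A\ge1$. Let $E$ be the range of $1(h^s\le AN)$, and let $R=2\sqrt A$. There are $C$ and $N_0$, depending only on $v,\beta,s,A$, such that for $N\ge N_0$ and every $\Psi\in\F$,
\begin{equation}\label{main-est2}
\sup_{t\in\rr}\|e^{-it\cH}\Psi-\cU_t\Psi\|\le CN^{-\frac18+\frac{15}{2s}}\|\Psi\|+\|1(d\Gamma(h^s)>AN)\Psi\| .
\end{equation}
Consequently, if $A=A(N)$ tends to infinity slowly enough, then for every $A_0>0$,
\begin{equation}\label{main-est3}
\lim_{N\to\infty}\ \sup\Big\{\|e^{-it\cH}\Psi-\cU_t\Psi\|:\ t\in\rr,\ \|\Psi\|=1,\ \ip\Psi{d\Gamma(h^s)\Psi}\le A_0N\Big\}=0 .
\end{equation}
\end{theorem}

For an $N$-particle state, the condition in \eqref{main-est3} reads $\operatorname{Tr}(h^s\gamma^{(1)}_\Psi)\le A_0$, where $\gamma^{(1)}_\Psi$ is the one-particle density matrix with trace one. Nothing else is assumed about $\Psi$.

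The scattering length $\mathfrak a$ of $v$ is given by $8\pi\mathfrak a=\ip{v^{1/2}}{(1+v^{1/2}(-2\Delta)^{-1}v^{1/2})^{-1}v^{1/2}}$. At the endpoint it is the only feature of $v$ that matters.

\begin{theorem}\label{main3}
Let $\beta=1$. Theorems \ref{main1} and \ref{main2} remain true if $u$ is replaced, in \eqref{system} and in the definitions of $\eta$, $\omega$ and $\alpha$, by the contact interaction
\[
\lambda_N\delta,\qquad\text{where}\quad\lambda_N=\frac{8\pi\mathfrak a}{1-8\pi\mathfrak a(4\pi)^{-3/2}N^{-3/4}} .
\]
In particular, two potentials with the same scattering length generate asymptotically the same evolution, in norm and uniformly in time, on all the states in \eqref{main-est3}.
\end{theorem}

Uniformity in time also identifies the many-body wave operators $\mathcal W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{it\cH}e^{-it\cK}$. They are obtained by quantizing the nonlinear scattering data.

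\begin{cor}\label{wave}
In the setting of Theorem \ref{main1}, the triple $(e^{-it\Delta}\phi_t,e^{-it\Delta}\gamma_t,\chi_t)$ has limits as $t\to\pm\infty$. Define $\cU_\pm$ by inserting these limits in \eqref{psi} and \eqref{U}. Then $\|\mathcal W_\pm^*\Psi-\cU_\pm\Psi\|$ is bounded by the right side of \eqref{main-est}.
\end{cor}

\begin{remark}
Fix orthonormal $\varphi_1,\dots,\varphi_D\in\Sigma$, let $E$ be their span, and take $R=2\|T_E\|^{1/2}$. Theorem \ref{main1} gives the error $CN^{-1/8}$ for every normalized $N$-particle state built from these orbitals. For the fragmented condensate $\Psi=\prod_j(n_j!)^{-1/2}a^*(\varphi_j)^{n_j}\Omega$, the amplitude in \eqref{U} is $e^{-\|z\|^2/2}\prod_j(n_j!)^{-1/2}\ip z{\varphi_j}^{n_j}$. The case $D=1$ is that of uncorrelated data, for which a rate at $\beta=1$ was left open in \cite{COS}.
\end{remark}

\begin{remark}
Some restriction on the data is necessary in Theorem \ref{main3}. Indeed, let $\cH,\cH'$ correspond to two different potentials, with $\beta=1$. On the two-particle sector, $\sup_t\|e^{-it\cH}-e^{-it\cH'}\|$ is positive and, by scaling, independent of $N$. We have not optimized the threshold $s>60$, and we do not treat states that merely have energy $O(N)$. For one squeezed state, bounded times and $\beta<3/4$, the power of $N$ in \cite{CZ} is better than ours.
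\end{remark}

Sections \ref{sec-phi} and \ref{sec-gamma} contain the estimates for \eqref{system}. Section \ref{sec-orth} proves the almost orthogonality theorem. Section \ref{sec-fock} constructs the approximate solution and proves the main results, and Section \ref{sec-err} estimates its defect.

From now on $N$ is large and $\|\phi_0\|_\Sigma\le R$. Implicit constants depend only on $v,\beta,R$. We take $t\ge0$, since negative times are handled in the same way, and we set
\[
\tau=\tau(t)=\langle t\rangle^{-3/2},\qquad \epsilon=N^{-1/8}=\mu^{-1/2}=N^{-1/2}\mu^{3/2}.
\]

\section{Global Estimates for the Condensate Equation}\label{sec-phi}

\begin{lemma}\label{lem-u}
The function $u$ is real and even, $\int u\ge0$, and
\[
\|V^{1/2}f\|_2^2\le\|V\|_1\lesssim N^{-1},\qquad \||x|^ju\|_1\lesssim N^{-j\beta}\ \ (j=0,1,2),\qquad \|\eta\|_2+\||x|\nabla\eta\|_2\lesssim\epsilon .
\]
\end{lemma}
\begin{proof}
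The inverse in \eqref{u} lies between $0$ and $1$, preserves real even functions, and maps $V^{1/2}$ to $V^{1/2}f$. This gives the assertions up to the first inequality. Write $u=NV^{1/2}\cdot V^{1/2}f$. H\"older's inequality gives the moment bounds, and also
\[
\||x|u\|_{3/2}\lesssim\||x|(NV)^{1/2}\|_6=\||x|v^{1/2}\|_6 .
\]
The kernel of $Y$ has the form $Y(x)=\mu Y_1(\mu x)$, where $|Y_1|+|x||\nabla Y_1|\lesssim|x|^{-1}e^{-|x|}$. Hence $\|Y\|_2$, $\||x|\nabla Y\|_2$ and $\|\nabla Y\|_{6/5}$ are $O(\mu^{-1/2})$. Finally, Young's inequality gives $\|\eta\|_2\le\|Y\|_2\|u\|_1$ and
\[
\||x|\nabla\eta\|_2\le\||x|\nabla Y\|_2\|u\|_1+\|\nabla Y\|_{6/5}\||x|u\|_{3/2}.\qedhere
\]
\end{proof}

In the rest of this section and in Section \ref{sec-gamma}, we use only that $u$ is a real even measure with $\int u\ge0$ that satisfies the moment bounds for $j=0,1$.

We need the following consequence of the Morawetz estimates \cite{GV2,CKSTT}; see also \cite[Chapter 3]{Tao}. The equation $i\partial_t\varphi=-\Delta\varphi+|\varphi|^2\varphi$ on $\rr^3$ is globally well-posed in $H^1$, and $\|\varphi\|_{L^2(\rr;W^{1,6})}$ is bounded uniformly for data in bounded subsets of $H^1$. Recall that $W^{1,6}\subset L^\infty$.

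\begin{prop}\label{prop-phi}
The solution of \eqref{phi-eq} is global, and
\begin{equation}\label{phi-decay}
\|\phi_t\|_{H^5}\lesssim1,\qquad \|\phi_t\|_{W^{2,\infty}}+\|\partial_t\phi_t\|_\infty\lesssim\tau .
\end{equation}
There are symplectic maps $S_t$ of $\mathfrak h$, depending on $\phi_0$, such that every other solution $\phi'$ with $\|\phi_0'\|_\Sigma\le R$ satisfies
\begin{gather}
\|\phi_t'-\phi_t\|_{H^j}\sim\|\phi_0'-\phi_0\|_{H^j}\qquad(j=0,2),\label{bilip}\\
\|\phi_t'-\phi_t-S_t(\phi_0'-\phi_0)\|_2\lesssim\|\phi_0'-\phi_0\|_{H^2}^2 .\label{taylor}
\end{gather}
\end{prop}
\begin{proof}
Convolution with $u$ is a superposition of translations. The usual product estimate therefore gives, for integers $j\ge0$,
\begin{equation}\label{moser}
\|(u*(f_1f_2))f_3\|_{\dot H^j}\lesssim\sum_{a=1}^3\|f_a\|_{\dot H^j}\prod_{b\ne a}\|f_b\|_\infty .
\end{equation}
Let $\varphi$ solve the cubic equation with coupling $\lambda=\int u$ and datum $\phi_0$. The quoted result, applied to $\sqrt\lambda\varphi$, bounds $\lambda\int\|\varphi\|_\infty^2dt$. By \eqref{moser}, Gronwall's inequality and the Strichartz estimates \cite{KT}, both $\varphi$ and $\nabla\varphi$ are bounded in $\mathcal X=L^\infty H^1\cap L^2W^{1,6}$. Since $\|\varphi(\cdot-y)-\varphi\|_{\mathcal X}\lesssim|y|$, it follows that
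\[
\|F(\varphi)-\lambda|\varphi|^2\varphi\|_{L^1H^1}\lesssim N^{-\beta}.
\]
Divide $[0,\infty)$ into boundedly many intervals $I$ on which $\|\varphi\|_{L^2(I;L^\infty)}\le\delta_0$, where $\delta_0$ is a small constant. On each of them, $d=\phi-\varphi$ satisfies
\[
\|d\|_{\mathcal X(I)}\lesssim\|d(\inf I)\|_{H^1}+N^{-\beta}+\delta_0\|d\|_{\mathcal X(I)}+\|d\|_{\mathcal X(I)}^2+\|d\|_{\mathcal X(I)}^3 .
\]
For large $N$, a continuity argument shows that $\phi$ is global and $\int\|\phi\|_\infty^2dt\lesssim1$.

We have $\||x|^5e^{-it\Delta}\phi\|_2=(2t)^5\|e^{-i|x|^2/4t}\phi\|_{\dot H^5}$, and $F$ commutes with multiplication by $e^{-i|x|^2/4t}$. Thus \eqref{moser} gives
\[
\|e^{-it\Delta}F(\phi)\|_\Sigma\lesssim\|\phi\|_\infty^2\|e^{-it\Delta}\phi\|_\Sigma .
\]
By Gronwall's inequality, $e^{-it\Delta}\phi_t$ is bounded in $\Sigma\subset H^5\cap W^{2,1}$. The dispersive estimate, Sobolev's inequality and the equation now give \eqref{phi-decay}.

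By \eqref{phi-decay}, $\|F(\phi')-F(\phi)\|_{H^j}\lesssim\tau^2\|\phi'-\phi\|_{H^j}$ for $j\le2$. Gronwall's inequality, in both directions of time, gives \eqref{bilip}. Let $S_t$ be the flow of the linearized equation
\[
i\partial_td=(-\Delta+\alpha)d+m^\sharp\bar d .
\]
It is symplectic because $\alpha$ is self-adjoint and $m^\sharp$ is symmetric. Its propagator is uniformly bounded on $\mathfrak h$ because $\|m^\sharp\|_\op\lesssim\tau^2$. The difference $\phi'-\phi$ solves this equation up to a source of $L^2$ norm $O(\tau\|\phi'-\phi\|_\infty\|\phi'-\phi\|_2)$. This proves \eqref{taylor}.
\end{proof}

\section{Estimates for the Pair Excitation Function}\label{sec-gamma}
Put $\mu_0=1$, $\mu_2=\mu^{3/2}$ and $\mu_4=\mu^{7/2}$. By \eqref{phi-decay} and \eqref{moser}, for $j\le4$,
\begin{equation}\label{coeff}
\|\alpha\|_{H^j\to H^j}+\|m\|_\op+\|m^\sharp\|_\op\lesssim\tau,\qquad \|m\|_{H^j}\lesssim\mu^{j+3/2}\tau .
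\end{equation}
The source $m$ is large in $L^2$, but its time integral is not. Write $[q]_j=\sum_{|a|\le j}\dia{\partial^aq}$.

\begin{lemma}\label{source}
For $j\in\{0,2,4\}$, a bounded interval $I$ and a time-dependent kernel $q$,
\[
\Big\|\int_Ie^{-is\Delta}\big(\omega(x-y)q\big)ds\Big\|_{H^j}\lesssim\mu_j\Big(\|[q]_j\|_{L^\infty(I)}+\|[\bS q]_j\|_{L^1(I)}+\|[q]_{j+1}\|_{L^2(I)}\Big).
\]
\end{lemma}
\begin{proof}
Let $\zeta=(1-2\Delta)^{-1}\omega$. Then $\|\zeta\|_{H^j}+\|\zeta\|_{W^{j+1,6/5}}\lesssim\mu_j$. For $j=0$ this holds because the Yukawa kernel lies in $L^2\cap W^{1,6/5}$. For $j=2,4$ it follows from elliptic regularity and the heat kernel bound $\|\omega\|_{H^{j-2}}+\|\omega\|_{W^{j-1,6/5}}\lesssim\mu^{j-1/2}$. With $\omega$ and $\zeta$ evaluated at $x-y$, we have the pointwise identity
\[
\omega q=\bS(\zeta q)-\zeta\bS q+\big(\zeta+2\nabla\zeta\cdot(\nabla_x-\nabla_y)\big)q .
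\]
The first term integrates to boundary terms. For these, and for the second term, use $\|\zeta q\|_{H^j}\lesssim\|\zeta\|_{H^j}[q]_j$. The third term and its derivatives of order at most $j$ have norm $O(\mu_j[q]_{j+1})$ in $L^{6/5}_{x-y}L^2_{x+y}$. To them we apply the dual endpoint Strichartz estimate \cite{KT} in the variable $x-y$. The free flow in $x+y$ is unitary, and Minkowski's inequality allows us to take the $L^2_{x+y}$ norm first.
\end{proof}

\begin{prop}\label{prop-gamma}
Equation \eqref{gamma-eq} has a global symmetric solution in $H^4$. For some $c>0$,
\[
\|\gamma\|_\op\le1-c,\qquad \|\gamma\|_{H^j}\lesssim\mu_j\quad(j=0,2,4),\qquad\|\partial_t\gamma\|_2\lesssim\mu^{3/2}.
\]
Moreover $|e^\chi|=\det(1-\gamma\bar\gamma)^{1/4}\le1$, and two solutions satisfy $\|\gamma_t-\gamma_t'\|_2\lesssim\|\phi_0-\phi_0'\|_{H^2}$.
\end{prop}
\begin{proof}
A local solution exists by contraction and is symmetric by uniqueness. Direct computation shows that $Z=1-\gamma\bar\gamma$ satisfies
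\[
i\partial_tZ=LZ-ZL^*,\qquad L=-\Delta+\alpha+\gamma\bar m .
\]
Hence $Z=U_LU_L^*$, where $U_L$ is the propagator of $L$. In particular $\|\gamma\|_\op<1$. It follows that $\|U_L^{-1}\|\le\exp\int\|m\|_\op dt\lesssim1$, which gives $\|\gamma\|_\op\le1-c$. The same equation gives $\partial_t\log\det Z=2\operatorname{Im}\ip m\gamma=4\operatorname{Re}\partial_t\chi$.

The $H^j$ norm of a kernel $q$ is equivalent to $\|\langle\nabla\rangle^jq\|_2+\|q\langle\nabla\rangle^j\|_2$. So \eqref{coeff} gives
\begin{equation}\label{tame}
\|\alpha\gamma+\gamma\alpha^T+\gamma\bar m\gamma\|_{H^j}\lesssim\tau\|\gamma\|_{H^j}.
\end{equation}
By \eqref{phi-decay}, the kernel $q=\phi\otimes\phi$ satisfies $[q]_5+[\bS q]_4\lesssim\tau$. Lemma \ref{source} and Gronwall's inequality give the $H^j$ bounds, and hence global existence. The bound on $\partial_t\gamma$ follows from the equation.

For two solutions, let $q=\phi\otimes\phi-\phi'\otimes\phi'$. By \eqref{bilip},
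\[
[q]_1+[\bS q]_0+\|\alpha-\alpha'\|_\op+\|m-m'\|_\op\lesssim\tau\|\phi_0-\phi_0'\|_{H^2}.
\]
Subtract the equations, and apply Lemma \ref{source} with $j=0$ and Gronwall's inequality.
\end{proof}

We also need decay in time. Estimates of this type for $\beta=0$ appear in \cite{NRS}.

\begin{prop}\label{prop-decay}
We have $\row\gamma+\dia\gamma\lesssim\mu^{3/2}\tau$ and $\row{\partial_t\gamma}+\dia{\partial_t\gamma}\lesssim\mu^{7/2}\tau$.
\end{prop}
\begin{proof}
For a linear combination $\ell$ of $x$ and $y$, let $L^p_\ell L^2$ be the $L^p$ norm in $\ell$ of the $L^2$ norm on the level sets of $\ell$. We use the dispersive estimate of Iorio and O'Carroll \cite{IO} (see also \cite{CGMZ}):
\begin{equation}\label{IO}
\|e^{it\Delta}q\|_{L^\infty_\ell L^2}\lesssim|t|^{-3/2}\|q\|_{L^1_{\ell'}L^2},\qquad \ell,\ell'\in\{x,y,x-y\},\quad\{\ell,\ell'\}\ne\{x,y\}.
\end{equation}
To see this, take orthogonal coordinates $(\ell,\ell^\perp)$. The flow in $\ell^\perp$ is unitary, so the left side is at most $C|t|^{-3/2}\|\int|q|\,d\ell\|_{L^2(d\ell^\perp)}$. Now change variables from $\ell$ to $\ell'$ at fixed $\ell^\perp$, and use Minkowski's inequality.

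Let $P$ be one of $1,\langle\nabla_x\rangle^2,\langle\nabla_y\rangle^2$. By the equation, \eqref{coeff} and \eqref{tame}, it suffices to bound $\row{P\gamma}+\dia{P\gamma}$ by $C\mu_2\tau$ when $P=1$ and by $C\mu_4\tau$ otherwise. For $t\le2$ this follows from Proposition \ref{prop-gamma}. Let $t\ge2$. By Lemma \ref{source} and \eqref{tame}, the part of the Duhamel integral over $[t-1,t]$ is $O(\mu_j\tau(t))$ in $H^j$, which is acceptable.

The remaining part is $\Gamma(t-1)$, where $\Gamma(s)=e^{i(t-s)\Delta}\gamma_s$. Put $n_P=1$ if $P=1$, and $n_P=\mu^2$ otherwise. At time $s$, H\"older's inequality gives
\[
\|Pm\|_{L^1_{x-y}L^2}+\|P(\alpha\gamma)\|_{L^1_xL^2}+\|P(\gamma\alpha^T)\|_{L^1_yL^2}\lesssim n_P\tau(s).
\]
Also $\int_0^{t-1}(t-s)^{-3/2}\tau(s)ds\lesssim\tau(t)$. By \eqref{IO}, the terms $m$ and $\alpha\gamma$ contribute $O(n_P\tau(t))$ to both norms of $P\Gamma$, and $\gamma\alpha^T$ contributes $O(n_P\tau(t))$ to the diagonal norm.

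For the other contributions we use
\[
\row{qq'}\le\row q\|q'\|_\op,\qquad\dia{qq'}\le\row q\|q'\|_2 .
\]
If $U=e^{i(t-s)\Delta}$ on $\mathfrak h$, the free evolution of a kernel $\gamma_sq'$ is $\Gamma(s)U^{-1}q'U$. By \eqref{coeff}, the integrand coming from $\gamma\alpha^T$ is therefore $O(\tau(s)\row{P\Gamma(s)})$ in the row norm. The integrand coming from $\gamma\bar m\gamma$ obeys this bound in both norms, except when $P=\langle\nabla_y\rangle^2$. In that case it is $O(\tau(s)\mu^{3/2}\row{\Gamma(s)})$. Apply Gronwall's inequality in $s$, first with $P=1$ and then with the other two choices. We obtain $\row{P\Gamma(s)}+\dia{P\Gamma(s)}\lesssim n_P\tau(t)$ for $s\le t-1$, as required.
\end{proof}

\section{Almost Orthogonality of Squeezed States}\label{sec-orth}
This section does not involve the dynamics. Write $\|\rho\|_{(\kappa)}=\|\kappa^\cN\rho\|$. Fix $0<c<1$, and let $\mathcal G_c$ be the set of symmetric kernels with $\|g\|_\op\le1-c$ and $\|g\|_2\le1/c$. Constants in this section depend only on $c$.

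\begin{theorem}\label{orth}
Let $E\subset\mathfrak h$ have dimension $D\ge1$, and let $\mathcal Z\subset E$ be a bounded Borel set. Let $\Phi:\mathcal Z\to\mathfrak h$ and $g:\mathcal Z\to\mathcal G_c$. Suppose that for each $z_0\in\mathcal Z$ there is a symplectic map $S:E\to\mathfrak h$ such that, for all $z\in\mathcal Z$,
\begin{gather*}
\|\Phi(z)-\Phi(z_0)\|\ge c\|z-z_0\|,\qquad\|g(z)-g(z_0)\|_2\le\delta\|z-z_0\|,\\
\|\Phi(z)-\Phi(z_0)-S(z-z_0)\|\le\delta\|z-z_0\|^2 .
\end{gather*}
There is $C=C(c)$ such that, if $C\delta D^{9/2}\le1$ and $\kappa=C\sqrt D$, then every measurable $\rho:\mathcal Z\to\F$ satisfies
\[
\Big\|\int_{\mathcal Z}W(\Phi(z))e^{B(g(z))}\rho(z)\,dz\Big\|^2\le CD\int_{\mathcal Z}\|\rho(z)\|_{(\kappa)}^2dz .
\]
\end{theorem}

Thus, if $\rho$ takes values in $\F_{\le n}$ with $n$ fixed, the loss is polynomial in $D$ and does not depend on the size of $\mathcal Z$. No regularity of $\rho$ is needed. We begin with two lemmas.

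\begin{lemma}\label{weights}
\textup{(a)} Let $\kappa\ge1$ and $X=e^{\lambda}e^{a^*(l)+B(q)}e^{a(l')+B(q')^*}$, where
\[
\vartheta:=|\lambda|+\kappa(\|l\|+\|l'\|)+\kappa^2(\|q\|_2+\|q'\|_2)\le\tfrac18 .
\]
Then $\|(X-1)\rho\|_{(\kappa)}\le C\vartheta\|\rho\|_{(2\kappa)}$, with an absolute constant $C$.

\textup{(b)} There is $\kappa_0=\kappa_0(c)\ge1$ such that, for $g,g'\in\mathcal G_c$ and $\zeta,\zeta'\in\mathfrak h$,
\[
|\ip{W(\zeta)e^{B(g)}\rho}{W(\zeta')e^{B(g')}\rho'}|\le Ce^{-\|\zeta-\zeta'\|^2/C}\|\rho\|_{(\kappa_0)}\|\rho'\|_{(\kappa_0)} .
\]
\end{lemma}
\begin{proof}
Write Fock vectors as power series in creation operators applied to $\Omega$. Let $\rho\cdot\rho'$ correspond to the product of the series. On sectors $j$ and $n-j$ we have $\|\rho_j\cdot\rho'_{n-j}\|^2\le\binom nj\|\rho_j\|^2\|\rho'_{n-j}\|^2$. The Cauchy--Schwarz inequality and the binomial theorem give
\begin{equation}\label{product}
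\|\rho\cdot\rho'\|_{(\kappa)}\le\|\rho\|_{(\kappa_1)}\|\rho'\|_{(\kappa_2)}\qquad\text{if }\kappa^{-2}=\kappa_1^{-2}+\kappa_2^{-2}.
\end{equation}
Also $\|e^{a^*(l)}\Omega\|_{(\kappa)}=e^{\kappa^2\|l\|^2/2}$ and $\|e^{B(q)}\Omega\|_{(\kappa)}=\det(1-\kappa^4q\bar q)^{-1/4}$.

(a) Two applications of \eqref{product} give $\|e^{a^*(l)+B(q)}\rho\|_{(\kappa')}\le C\|\rho\|_{(\sqrt2\kappa')}$ for $0<\kappa'\le\kappa$, and likewise for $l',q'$. Taking $\kappa'=(2\kappa)^{-1}$ and passing to adjoints gives
\[
\|e^{a(l')+B(q')^*}\rho\|_{(\sqrt2\kappa)}\le C\|\rho\|_{(2\kappa)} .
\]
Thus $\|X\rho\|_{(\kappa)}\le C\|\rho\|_{(2\kappa)}$. This bound persists if all three exponents are multiplied by a complex number of modulus at most $1/(8\vartheta)$. The Schwarz lemma in that number gives (a).

(b) Choose $1<\kappa_*<\kappa_1$ with $\kappa_1^2(1-c)<1$. By \eqref{product}, the vectors $\xi=e^{B(g)}\rho$ and $\xi'=e^{B(g')}\rho'$ satisfy $\|\xi\|_{(\kappa_*)}\le C\|\rho\|_{(\kappa_0)}$ and $\|\xi'\|_{(\kappa_*)}\le C\|\rho'\|_{(\kappa_0)}$ for a suitable $\kappa_0$. By the Weyl relations we may assume that $\zeta=0$ and $\zeta'=rl$, with $r\ge0$ and $\|l\|=1$.

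Let $P=a(l)+a^*(l)$ and $\theta\in\rr$. Then $e^{\theta P}=e^{\theta^2/2}e^{\theta a^*(l)}e^{\theta a(l)}$. Using \eqref{product} and its adjoint, with the intermediate weight $\sqrt{\kappa_*}$, we get $\|e^{\theta P}\xi\|\le e^{C\theta^2}\|\xi\|_{(\kappa_*)}$. Since $PW(\zeta')=W(\zeta')(P+2r)$,
\[
|\ip\xi{W(\zeta')\xi'}|\le e^{-2\theta r}\|e^{\theta P}\xi\|\,\|e^{-\theta P}\xi'\| .
\]
Take $\theta$ to be a small multiple of $r$.
\end{proof}

The next lemma treats linear $\Phi$ and constant $g$. It is here that the symplectic structure prevents a loss exponential in $D$.

\begin{lemma}\label{linear}
Let $S:E\to\mathfrak h$ be symplectic, let $g\in\mathcal G_c$, and put $\kappa'=2\kappa_0\sqrt{2D+1}$. For $\rho$ with bounded support,
\[
\Big\|\int_EW(Sz)e^{B(g)}\rho(z)\,dz\Big\|^2\le C\int_E\|\rho(z)\|_{(\kappa')}^2dz .
\]
\end{lemma}
\begin{proof}
Let $\mathbb U$ be a unitary Bogoliubov transformation with $\mathbb U\Omega$ proportional to $e^{B(g)}\Omega$. The operator $e^{B(g)}$ commutes with creation operators, and $\mathbb U^*a^*(l)\mathbb U$ is the sum of a creation and an annihilation operator. Hence $\mathbb U^*e^{B(g)}\F_{\le n}\subset\F_{\le n}$. Moreover, $\mathbb U^*W(Sz)\mathbb U=W(S'z)$ with $S'$ symplectic.

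Let $E'$ be the complex span of $S'E$, so that $\dim E'\le2D$. The operators $W(S'z)$ act on the first factor of $\F=\F(E')\otimes\F(E'^\perp)$, and they satisfy the Weyl relations of $E$. By the Stone--von Neumann theorem, this representation is a multiple of the Fock representation of $E$. Moyal's orthogonality relations \cite[Chapter 1]{Fol} then give, for each unit vector $\xi\in\F(E')$,
\[
\int_EW(S'z)|\xi\rangle\langle\xi|W(S'z)^*dz\le1 .
\]
Indeed, the integral is the identity tensored with a partial trace of $|\xi\rangle\langle\xi|$.

Let $\Pi_n$ be the projection onto states with at most $n$ particles in $E'$. Its rank on $\F(E')$ is at most $\binom{2D+n}n\le(2D+1)^n$. Therefore $\int\|\Pi_nW(S'z)^*\Theta\|^2dz\le(2D+1)^n\|\Theta\|^2$ for all $\Theta\in\F$. Since $\Pi_n$ is the identity on $\F_{\le n}$, duality shows that the $n$-particle component $\rho_n$ satisfies
\[
\Big\|\int W(Sz)e^{B(g)}\rho_n\,dz\Big\|^2\le(2D+1)^n\int\|e^{B(g)}\rho_n\|^2dz\le C4^{-n}\int\|\rho\|_{(\kappa')}^2dz .
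\]
The last step uses Lemma \ref{weights}(b) with $\zeta=\zeta'$. Take square roots and sum over $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orth}]
We use a covering familiar from dimension theory \cite{Ost}. Identify $E$ with $\rr^{2D}$, and let $r=C_1\sqrt D$ with $C_1$ large. For $0\le j\le2D$, let $\mathcal C_j$ be the set of points with no coordinate in $r\big([j,j+1)+(2D+1)\mathbb Z\big)$. Each coordinate of a point excludes exactly one value of $j$, so these $2D+1$ sets cover $E$. Each $\mathcal C_j$ is a union of cubes of diameter $O(D^2)$, at distance at least $r$ from one another. By the Cauchy--Schwarz inequality, it suffices to prove the estimate without the factor $D$ when $\rho$ is supported in one $\mathcal C_j$.

Expand the square as a sum over pairs of cubes. By Lemma \ref{weights}(b), the lower bound on $\Phi$ and Schur's test, the pairs of distinct cubes contribute at most $C\int\|\rho\|_{(\kappa_0)}^2dz$ times
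\[
\int_{\|z\|\ge r}e^{-\|z\|^2/C}dz\le e^{-r^2/2C}(2C)^D .
\]
This is at most $1$ if $C_1$ is large enough.

Now consider one cube, and fix a point $z_0\in\mathcal Z$ in it. For $z\in\mathcal Z$ in the cube, put $l=\Phi(z)-\Phi(z_0)-S(z-z_0)$, $g=g(z)$ and $g_0=g(z_0)$. Then $\|l\|\le C\delta D^4$ and $\|g-g_0\|_2\le C\delta D^2$. The commutation relations give
\begin{equation}\label{recenter}
W(l)e^{B(g)}=e^{B(g_0)}X,\qquad X=e^{-\frac12\|l\|^2+\frac12\ip l{g\bar l}}\,e^{a^*(l-g\bar l)+B(g-g_0)}\,e^{-a(l)} .
\end{equation}
Since $\delta D^{9/2}$ is small, Lemma \ref{weights}(a) gives $\|X\rho\|_{(\kappa')}\le C\|\rho\|_{(2\kappa')}$. Up to a phase, which we absorb in $\rho$, the integrand equals $W(\Phi(z_0)-Sz_0)W(Sz)e^{B(g_0)}X\rho$. By Lemma \ref{linear}, the squared norm of its integral over the cube is at most $C$ times the integral of $\|\rho\|_{(2\kappa')}^2$ over the cube. Summing over the cubes completes the proof.
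\end{proof}

\section{Fock Space Estimates}\label{sec-fock}
We now correct $\psi_t(z)$ so that it solves the Schr\"odinger equation up to a small defect of the form allowed in Theorem \ref{orth}. Duhamel's formula is applied only after integration in $z$. As a result, the only property of $e^{-it\cH}$ that we need is unitarity.

\subsection{Explicit Form of the Reduced Hamiltonian}
As in \cite{BDS,BCS}, we describe short-range correlations by an explicit kernel. Put
\[
k(x,y)=-\eta(x-y)\phi(x)\phi(y),\qquad g=\gamma+k .
\]
By \eqref{scat},
\begin{equation}\label{Sk}
\bS k=m-m^\sharp+\nu,\qquad \nu=2\nabla\eta\cdot(\nabla_x-\nabla_y)(\phi\otimes\phi)-\eta\,\bS(\phi\otimes\phi).
\end{equation}
On the set $x-y=r$, the $L^2$ norm of $(\nabla_x-\nabla_y)(\phi\otimes\phi)$ is $O(|r|\tau)$. So Lemma \ref{lem-u} and \eqref{phi-decay} give
\begin{equation}\label{k-est}
\|\nu\|_2+\|k\|_2+\row k+\|\partial_tk\|_2+\row{\partial_tk}\lesssim\epsilon\tau .
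\end{equation}
In particular $\|g\|_\op<1$. On vectors with finitely many sectors, define the nonunitary map
\begin{equation}\label{T}
\mathcal T=e^{\tilde\chi}\,W(\sqrt N\phi)e^{B(g)}e^{-B(k)^*},\qquad\tilde\chi=\chi-\tfrac12\ip k\gamma .
\end{equation}
Write $\phi_x=\phi(x)$ and $k_x=k(x,\cdot)$, and similarly for other kernels. Then $a_x^*\mathcal T=\mathcal T(\sfd_x+\sqrt N\bar\phi_x)$ and $a_x\mathcal T=\mathcal T(\sfb_x+\sqrt N\phi_x)$, where
\[
\sfd_x=a_x^*+a(k_x),\qquad \sfb_x=a_x+\sfc_x,\qquad \sfc_x=\int g(x,y)\sfd_y\,dy .
\]
Let $p(x,y)=N\phi_x\phi_y+k(x,y)=Nf(x-y)\phi_x\phi_y$. Since $[a_x,\sfc_y]=g(x,y)$ and $[a(k_x),a_y^*]=\bar k(x,y)$,
\begin{align*}
\mathsf P&:=(\sfb_x+\sqrt N\phi_x)(\sfb_y+\sqrt N\phi_y)=a_xa_y+\mathsf R_{xy}+p,\\
\mathsf P'&:=(\sfd_x+\sqrt N\bar\phi_x)(\sfd_y+\sqrt N\bar\phi_y)=a_x^*a_y^*+\mathsf R_{xy}'+\bar p,
\end{align*}
with
\begin{align*}
\mathsf R_{xy}&=\sqrt N(\phi_x\sfb_y+\phi_y\sfb_x)+\gamma(x,y)+\sfc_xa_y+\sfc_ya_x+\sfc_x\sfc_y,\\
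\mathsf R_{xy}'&=\sqrt N(\bar\phi_x\sfd_y+\bar\phi_y\sfd_x)+a_x^*a(k_y)+a_y^*a(k_x)+a(k_x)a(k_y).
\end{align*}
Put $\mathsf v=(V(x-y)/2)^{1/2}$. Define $\cQ,\cR$ from $\F$ to $L^2(\rr^6;\F)$, and $\cR'$ in the opposite direction, by
\[
(\cQ\xi)(x,y)=\mathsf v\,a_xa_y\xi,\qquad(\cR\xi)(x,y)=\mathsf v\,\mathsf R_{xy}\xi,\qquad\cR'\Xi=\int\mathsf v\,\mathsf R_{xy}'\Xi(x,y)\,dxdy .
\]
Thus $\cH=\cK+\cQ^*\cQ$.

\begin{lemma}\label{identity}
Let $\xi(t)\in\F_{\le n}$ have components in $C_tH^2\cap C^1_tL^2$. Then
\[
(\cH-i\partial_t)\mathcal T\xi=\mathcal T\Big[\cK-i\partial_t+(\cQ^*+\cR')(\cQ+\cR)+B(m+\nu)^*+\cM+\sigma\Big]\xi,
\]
where
\begin{align*}
\cM&=\frac12\int M(x,y)\sfd_x\sfd_y\,dxdy+\int(g\overline{m^\sharp})(x,y)\sfd_xa_y\,dxdy,\\
M&=\nu-\alpha\gamma-\gamma\alpha^T+g\overline{m^\sharp}g-\gamma\bar m\gamma,\qquad 2\sigma=\ip\nu\gamma-\ip k{\bS\gamma+m}.
\end{align*}
\end{lemma}
\begin{proof}
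For fixed $N$ the potential is bounded, and $\phi,g,k\in C_tH^2\cap C_t^1L^2$. The sectors of $\mathcal T\xi$ and of $\cK\mathcal T\xi$ decay exponentially, by \eqref{product}. So $\mathcal T\xi$ is $C^1$ in $\F$ and continuous in the domain of $\cH$, which justifies the following computation.

Moving $\cK-i\partial_t$ through the four factors of $\mathcal T$ and using \eqref{phi-eq}, we obtain
\begin{equation}\label{kin}
\cK-i\partial_t-i\partial_t\tilde\chi-NJ[u]-\sqrt N\int(F\sfd_x+\bar F\sfb_x)+\frac12\int(\bS g)\sfd_x\sfd_y+B(\bS k)^*,
\end{equation}
where $F=F(\phi)(x)$. The interaction becomes $\frac12\int V\mathsf P'\mathsf P$. We write
\[
\mathsf P'\mathsf P=(\mathsf P'-\bar p)(\mathsf P-p)+p\mathsf P'+\bar p\mathsf P-|p|^2 .
\]
Since $Vp=m^\sharp$ and $\int V|p|^2=NJ[u]-J[u\eta]$, the interaction equals
\begin{equation}\label{int}
\begin{aligned}
&(\cQ^*+\cR')(\cQ+\cR)+\frac12\int m^\sharp\sfd_x\sfd_y+\frac12\int\overline{m^\sharp}\sfb_x\sfb_y\\
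&\qquad+\sqrt N\int(F\sfd_x+\bar F\sfb_x)+\frac N2J[u]+\frac12J[u\eta].
\end{aligned}
\end{equation}
The linear terms of \eqref{kin} and \eqref{int} cancel. Next,
\[
\frac12\int\overline{m^\sharp}\sfb_x\sfb_y=B(m^\sharp)^*+\frac12\ip{m^\sharp}\gamma-\frac12J[u\eta]+\int(g\overline{m^\sharp})\sfd_xa_y+\frac12\int(g\overline{m^\sharp}g)\sfd_x\sfd_y .
\]
By \eqref{Sk} and \eqref{gamma-eq}, $\bS k+m^\sharp=m+\nu$ and $\bS g+m^\sharp=\nu-\alpha\gamma-\gamma\alpha^T-\gamma\bar m\gamma$. This identifies all the operator terms.

By \eqref{chi-eq} and $J[\eta\omega]=-\ip km$, twice the remaining scalar is
\[
\ip{m^\sharp-m}\gamma-\ip km+i\partial_t\ip k\gamma .
\]
This equals $2\sigma$, because $m^\sharp-m=\nu-\bS k$ and $\ip{\bS k}\gamma=\ip k{\bS\gamma}+i\partial_t\ip k\gamma$.
\end{proof}

\subsection{The Corrector}
The term $\cQ^*\cR\Omega$ need not be small in norm. We remove it by a finite iteration, as is done in \cite{GM,CZ}. Those papers invert a time-dependent operator, whereas we use the resolvent of $G=\cH+1$. Define
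\begin{equation}\label{xi}
\xi_0=\Omega,\qquad\xi_{j+1}=-G^{-1}\cQ^*\cR\xi_j,\qquad\xi=\xi_0+\xi_1+\xi_2+\xi_3 .
\end{equation}
Then $\xi_j\in\F_{\le4j}$. The vector $\xi_1$ plays the role of the cubic transformation in \cite{BBCS,COS}. The following proposition is proved in Section \ref{sec-err}.

\begin{prop}\label{defect}
We have $\|\xi-\Omega\|\lesssim N^{-1/2}$ and $(\cH-i\partial_t)\mathcal T\xi=\mathcal T(r_1+r_2)$, where
\[
r_1\in\F_{\le4},\quad\|r_1\|\lesssim\epsilon\tau,\qquad r_2\in\F_{\le16},\quad\|r_2\|\lesssim N^{-1/2}\tau .
\]
\end{prop}

\subsection{Proofs of the Main Results}
\begin{proof}[Proof of Theorem \ref{main1}]
Let $\|\Psi\|=1$. Fix $t$, and consider the maps $z\mapsto\sqrt N\phi_t$ and $z\mapsto\gamma_t$ on $E_R$. By Propositions \ref{prop-phi} and \ref{prop-gamma} and by \eqref{E}, they satisfy the hypotheses of Theorem \ref{orth}, with $c$ independent of $t,N,E$ and with $\delta\lesssim N^{-1/4}$. Here $\delta D^{9/2}\lesssim N^{-1/40}$ is small. Put
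\[
I_t[\rho]=\int_{E_R}\ip{\psi_0(z)}\Psi\,e^{\chi_t}W(\sqrt N\phi_t)e^{B(\gamma_t)}\rho(z)\,dz,
\]
so that $\cU_t\Psi=I_t[\Omega]$. Theorem \ref{orth}, \eqref{resolution} and $|e^\chi|\le1$ give
\begin{equation}\label{I}
\|I_t[\rho]\|\lesssim\sqrt D\,\sup_z\|\rho(z)\|_{(\kappa)},\qquad\kappa=C\sqrt D .
\end{equation}
We have $\mathcal T=e^\chi W(\sqrt N\phi)e^{B(\gamma)}X$, where $X=e^{-\ip k\gamma/2}e^{B(k)}e^{-B(k)^*}$. By \eqref{k-est}, Lemma \ref{weights}(a) applies to $X$ with $\vartheta\lesssim D\epsilon\le N^{-3/40}$. Proposition \ref{defect} and $D^6\le N^{3/8}$ then give
\begin{align*}
\|X\xi-\Omega\|_{(\kappa)}&\lesssim D\epsilon+D^6N^{-1/2}\lesssim D^2\epsilon,\\
\|X(r_1+r_2)\|_{(\kappa)}&\lesssim(D^2\epsilon+D^8N^{-1/2})\tau\lesssim D^2\epsilon\tau .
\end{align*}
All these vectors depend continuously on $(t,z)$. We may thus integrate Duhamel's formula for $\mathcal T\xi$ over $z$, and obtain
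\[
I_t[X\xi]-e^{-it\cH}I_0[X\xi]=i\int_0^te^{-i(t-s)\cH}I_s[X(r_1+r_2)]\,ds .
\]
Since $\tau$ is integrable, \eqref{I} yields
\begin{equation}\label{intertwine}
\sup_t\|\cU_t-e^{-it\cH}\cU_0\|\lesssim D^{5/2}\epsilon .
\end{equation}

It remains to estimate $(1-\cU_0)\Psi$. Since $0\le\cU_0\le1$, the component of $\Psi$ orthogonal to $\F_{E,R}$ contributes at most its norm. Let $\Psi\in\F_{E,R}$ be normalized, and let $\theta=N^{-1/4}/2$. The eigenvalues $\lambda_j$ of $T_E$ satisfy $\theta\lambda_j\le1/2$. In the corresponding occupation number basis, the operator $\int_Ee^{\theta\|z\|_\Sigma^2}|\psi_0(z)\rangle\langle\psi_0(z)|\,dz$ is diagonal, with entries
\[
\prod_j(1-\theta\lambda_j)^{-n_j-1}\le\exp\Big(2\theta\sum_j\lambda_jn_j+D\Big).
\]
By Markov's inequality,
\[
\|(1-\cU_0)\Psi\|^2\le\int_{E\setminus E_R}|\ip{\psi_0(z)}\Psi|^2dz\le e^{-\theta R^2N/2+D}\lesssim\epsilon^2 .
\]
Together with \eqref{intertwine}, this proves \eqref{main-est}.
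\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Here $D\le C(AN)^{3/s}$, and $\|z\|_\Sigma\le(AN)^{5/(2s)}\|z\|_2$ on $E$. So \eqref{E} holds for large $N$. A state in the range of $1(d\Gamma(h^s)\le AN)$ has no particle outside $E$, and it lies in $\F_{E,R}$ because $h^5\le h^s$. Hence \eqref{main-est} implies \eqref{main-est2}. For the states in \eqref{main-est3}, the last term of \eqref{main-est2} is at most $(A_0/A)^{1/2}$. Choose $A(N)\to\infty$ so slowly that $N\ge N_0$ and the first term still tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The formula for the heat kernel gives
\[
N^{-1}Y(x/N)=\frac1{8\pi|x|}-(4\pi)^{-3/2}N^{-3/4}+O(N^{-9/4}|x|^2).
\]
After a unitary dilation, $V^{1/2}YV^{1/2}$ therefore equals
\[
v^{1/2}(-2\Delta)^{-1}v^{1/2}-(4\pi)^{-3/2}N^{-3/4}|v^{1/2}\rangle\langle v^{1/2}|+O(N^{-9/4})
\]
in operator norm. The formula for the inverse of a rank one perturbation gives $\int u=\lambda_N+O(N^{-9/4})$. Since $u$ is even, Lemma \ref{lem-u} shows that $\hat u(p)=\int e^{-ip\cdot x}u\,dx$ satisfies
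\begin{equation}\label{uhat}
|\hat u(p)-\lambda_N|\lesssim\min(1,N^{-2}\langle p\rangle^2).
\end{equation}

Use primes for the objects built from $\lambda_N\delta$. Sections \ref{sec-phi} and \ref{sec-gamma} apply to them. By \eqref{uhat}, $\|F(\phi)-\lambda_N|\phi|^2\phi\|_{H^2}\lesssim N^{-2}\tau$, and so $\|\phi-\phi'\|_{H^2}\lesssim N^{-2}$. The same bound gives $\|\eta-\eta'\|_2\lesssim N^{-1/2}$ and $\|\omega-\omega'\|_2\lesssim N^{-2}\mu^{7/2}=N^{-9/8}$. Hence
\[
\|m-m'\|_2\lesssim N^{-9/8}\tau,\qquad\|(\alpha-\alpha')\gamma\|_2\lesssim N^{-2}\tau\|\gamma\|_{H^2},\qquad\|\eta\omega-\eta'\omega'\|_1\lesssim\epsilon .
\]
Gronwall's inequality gives $\|\gamma-\gamma'\|_2\lesssim N^{-9/8}$. The quantities $\ip m\gamma$, $NJ[u]$ and $J[\eta\omega]$ therefore change by $O(N^{-3/4}\tau)$, $O(N^{-1}\tau)$ and $O(\epsilon\tau)$, respectively. Thus $|\chi-\chi'|\lesssim\epsilon$.

With $l=\sqrt N(\phi'-\phi)$, we have $W(\sqrt N\phi')=e^{iO(1/N)}W(\sqrt N\phi)W(l)$. By \eqref{recenter} and Lemma \ref{weights}(a), $\cU_t'\Psi-\cU_t\Psi=I_t[\rho]$ with $\sup_z\|\rho\|_{(\kappa)}\lesssim\epsilon$. The theorem follows from \eqref{I}.
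\end{proof}

\begin{proof}[Proof of Corollary \ref{wave}]
For fixed $N$, the terms of \eqref{system} other than the Laplacians are integrable in time, by \eqref{phi-decay}, \eqref{coeff} and \eqref{tame}. So the limits exist, and $e^{it\cK}\cU_t\Psi\to\cU_\pm\Psi$ by dominated convergence. Since $V\in L^2$, the wave operators exist on each sector by Cook's method \cite[Section XI.5]{RS}. Thus $e^{it\cK}e^{-it\cH}\Psi$ converges weakly to $\mathcal W_\pm^*\Psi$. Pass to the limit in \eqref{main-est}.
\end{proof}

\section{Estimates for the Error Terms}\label{sec-err}
It remains to prove Proposition \ref{defect}. In this section all operators are restricted to sectors with at most $16$ particles, and $O(\cdot)$ refers to norms. Put
\begin{align*}
\Theta(x,y)&=\mathsf v\sqrt N\big(\phi_xa^*(\gamma_y)+\phi_ya^*(\gamma_x)\big)\Omega,\\
\cR_0'\Xi&=\int\mathsf v\sqrt N(\bar\phi_xa_y^*+\bar\phi_ya_x^*)\Xi(x,y)\,dxdy .
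\end{align*}

\begin{lemma}\label{bounds}
The following estimates hold:
\begin{subequations}
\begin{gather}
\|\cQ\|\lesssim N,\qquad\|\cQ G^{-1/2}\|\le1,\qquad\|G^{-1}\cQ^*\|\lesssim N^{-1/2},\label{b1}\\
\|\cR\|+\|\cR'\|\lesssim\tau,\qquad\|\partial_t\cR\|\lesssim\mu^{3/2}\tau,\qquad\|\cR\Omega-\Theta\|+\|\cR'-\cR_0'\|\lesssim\epsilon\tau,\label{b2}\\
\|\cM\|\lesssim\tau,\qquad\|B(m+\nu)^*\|\lesssim\mu^{3/2}\tau,\qquad|\sigma|+\|\cM\Omega+B(\alpha\gamma+\gamma\alpha^T)\Omega\|\lesssim\epsilon\tau .\label{b3}
\end{gather}
\end{subequations}
\end{lemma}
\begin{proof}
The first two bounds in \eqref{b1} follow from $\|V\|_\infty\lesssim N^2$ and $\cQ^*\cQ\le G$. Since $V\ge0$, the Trotter formula gives $|G^{-1}\psi|\le(1-\Delta)^{-1}|\psi|$ pointwise on each sector. Sobolev's inequality in $x_1-x_2$ then gives $\|V(x_1-x_2)^{1/2}G^{-1}\psi\|\lesssim\|V\|_1^{1/2}\|\psi\|$. The third bound follows by duality.

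For \eqref{b2}, note that $\|\sfc_x\|\lesssim\|g_x\|_2$ and $\|g\|_2\lesssim1$. Hence $\int(\|a_y\psi\|^2+\|\sfc_y\psi\|^2)dy\lesssim\|\psi\|^2$. The terms of $\cR$ that contain $\sqrt N$ thus have norm $O((N\|V\|_1)^{1/2}\|\phi\|_\infty)=O(\tau)$. By Proposition \ref{prop-decay} and \eqref{k-est}, the other terms have norm at most
\[
C\|V\|_1^{1/2}(\dia\gamma+\row g)\lesssim N^{-1/2}\mu^{3/2}\tau=\epsilon\tau .
\]
Since $\sfb_y\Omega=a^*(\gamma_y)\Omega+a^*(k_y)\Omega$, the estimate for $\cR\Omega-\Theta$ follows as well. The adjoint of $\cR'$ consists of terms of the same types, with $a^*(k_x)$ in place of $\sfc_x$. This gives both estimates for $\cR'$. Finally, $\|\partial_t\sfc_x\|\lesssim\|\partial_tg_x\|_2+\|g_x\|_2$, and so
\[
\|\partial_t\cR\|\lesssim\tau(1+\|\partial_tg\|_2)+N^{-1/2}\big(\dia{\partial_t\gamma}+\row{\partial_tg}+\row g\big)\lesssim\mu^{3/2}\tau .
\]

For \eqref{b3}, each quadratic operator is bounded by a constant times the $L^2$ norm of its kernel. So the first two bounds and the bound on $\sigma$ follow from \eqref{coeff}, \eqref{tame} and \eqref{k-est}. Since $|\hat u(p)-\hat\omega(p)|\lesssim|p|^2/\mu^2$,
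\[
\|(\overline{m^\sharp}-\bar m)\gamma\|_2\lesssim\tau\mu^{-2}\|\gamma\|_{H^2}\lesssim\epsilon\tau .
\]
With \eqref{k-est}, this gives $\|M+\alpha\gamma+\gamma\alpha^T\|_2\lesssim\epsilon\tau$. It remains to note that $\cM\Omega=B(M)\Omega+\frac12\ip kM\Omega$.
\end{proof}

The term $\cM\Omega$ is of order one. It is cancelled by the corrector, which inserts the scattering solution $f$ in the interaction between the condensate and an excited particle.

\begin{lemma}\label{three}
We have $\cR'(\cQ\xi_1+\cR\Omega)=B(\alpha\gamma+\gamma\alpha^T)\Omega+O(\epsilon\tau)$.
\end{lemma}
\begin{proof}
Let $w=1-f=\eta/N$. We first show that
\begin{equation}\label{claim}
\cQ G^{-1}\cQ^*\Theta=w(x-y)\Theta+O(\epsilon).
\end{equation}
For $\Xi\in L^2(\rr^9)$, let $\iota\Xi=\int\Xi(x_1,x_2,x_3)a_{x_1}^*a_{x_2}^*a_{x_3}^*\Omega$. Write $V_{ij}=V(x_i-x_j)$, and similarly for other functions. The map $\iota$ is bounded, and it intertwines $G$ with $G_3=1-\Delta+V_{12}+V_{13}+V_{23}$. Put $\theta=\sqrt N\phi(x_1)\gamma(x_2,x_3)$, so that $\cQ^*\Theta=\iota(V_{12}\theta)$. By \eqref{scat}, $(-2\Delta+V)w=V-\omega/N$. Therefore
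\begin{equation}\label{G3}
\begin{aligned}
G_3(w_{12}\theta)-V_{12}\theta={}&-N^{-1}\omega_{12}\theta-2(\nabla w)_{12}\cdot(\nabla_1-\nabla_2)\theta\\
&+w_{12}(1-\Delta)\theta+(V_{13}+V_{23})w_{12}\theta .
\end{aligned}
\end{equation}
We bound $\phi$ and its derivatives in $L^\infty$, and integrate first in $x_1$. For $|a|\le2$ and $j=1,2$, this gives
\begin{align}
\|N^{-1}\omega_{12}\theta\|_2&\lesssim N^{-1/2}\|\omega\|_2\lesssim\epsilon,\qquad
\|w_{12}\partial^a\theta\|_2\lesssim N^{-1/2}\|\eta\|_2\|\gamma\|_{H^2}\lesssim\epsilon,\notag\\
\|V_{j3}^{1/2}w_{12}\theta\|_2&\lesssim(N\|V\|_1)^{1/2}\|w\|_2\dia\gamma\lesssim\epsilon .\label{exchange}
\end{align}
With $P=(\nabla_1-\nabla_2)\theta$, we have $(\nabla w)_{12}\cdot P=\nabla_1\cdot(w_{12}P)-w_{12}\nabla_1\cdot P$, which is $O(\epsilon)$ in $H^{-1}$. Since $G_3\ge1-\Delta$ and $G_3\ge V_{j3}$, applying $G_3^{-1/2}$ to \eqref{G3} gives a function of norm $O(\epsilon)$. By \eqref{b1},
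\[
\cQ G^{-1}\cQ^*\Theta=\cQ\iota(w_{12}\theta)+O(\epsilon).
\]
The vector $\cQ\iota(w_{12}\theta)$ is a sum of six terms, one for each way of contracting $a_xa_y$. The two terms in which $x_1$ and $x_2$ are contracted add up to $w(x-y)\Theta$. The other four are $O(\epsilon)$ by \eqref{exchange}. This proves \eqref{claim}.

Since $\|\cQ G^{-1}\cQ^*\|\le1$, it follows from \eqref{b2} and \eqref{claim} that
\[
\cQ\xi_1+\cR\Omega=(1-\cQ G^{-1}\cQ^*)\cR\Omega=f(x-y)\Theta+O(\epsilon).
\]
Moreover $\|f\Theta\|\lesssim1$, by Lemma \ref{lem-u}. By \eqref{b2}, the vector in the lemma therefore equals, up to $O(\epsilon\tau)$,
\[
\cR_0'(f\Theta)=\int u(x-y)\bar\phi_ya_x^*\big(\phi_xa^*(\gamma_y)+\phi_ya^*(\gamma_x)\big)\Omega\,dxdy=B(\alpha\gamma+\gamma\alpha^T)\Omega .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{defect}]
By \eqref{xi} and Lemma \ref{bounds}, for $j=1,2,3$,
\begin{equation}\label{xi-est}
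\|\xi_j\|\lesssim N^{-j/2}\tau,\qquad\|\cQ\xi_j\|\lesssim N^{-(j-1)/2}\tau,\qquad\|\partial_t\xi_j\|\lesssim N^{-j/2}\mu^{3/2}\tau .
\end{equation}
Since $G^{-1}$ maps each sector into $H^2$, Lemma \ref{identity} applies to $\xi$. We have $\cH\Omega=0$ and $\cH\xi_j=-\cQ^*\cR\xi_{j-1}-\xi_j$. The sum telescopes:
\[
(\cK+\cQ^*\cQ+\cQ^*\cR)\xi=\cQ^*\cR\xi_3-(\xi-\Omega).
\]
Hence the defect is $\mathcal T(r_1+r_2)$, with
\begin{align*}
r_1&=\cR'(\cQ\xi_1+\cR\Omega)+(\cM+\sigma)\Omega+\big(B(m+\nu)^*-i\partial_t\big)\xi_1,\\
r_2&=\cQ^*\cR\xi_3+(\cR'\cR+\cM+\sigma-1)(\xi-\Omega)+\big(\cR'\cQ+B(m+\nu)^*-i\partial_t\big)(\xi_2+\xi_3).
\end{align*}
The operators $\cQ^*$, $\cR$ and $\cM$ create at most two particles, $\cR'$ creates at most one, and $\cQ$ removes two. Thus $r_1\in\F_{\le4}$ and $r_2\in\F_{\le16}$.

By Lemma \ref{three} and \eqref{b3}, the first two terms of $r_1$ add up to $O(\epsilon\tau)$. The third is $O(N^{-1/2}\mu^{3/2}\tau)=O(\epsilon\tau)$. In $r_2$, the first term is $O(N\cdot N^{-3/2}\tau)$. The other two are $O(N^{-1/2}\tau)$, by \eqref{xi-est}, Lemma \ref{bounds} and $\mu^{3/2}\le N^{1/2}$.
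\end{proof}

\end{document}
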